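\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\CC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[CR homeomorphisms in arbitrary codimension]
{Smoothness of CR homeomorphisms between strictly pseudoconvex manifolds of arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

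\subjclass[2020]{32H40, 32V10, 32V40}

\begin{abstract}
We prove that every CR homeomorphism between smooth, minimal, strictly pseudoconvex generic submanifolds of $\C^N$ is a smooth diffeomorphism (see Theorems~\ref{main} and~\ref{classical}). The codimension is arbitrary, no modulus of continuity is assumed, and the Levi form need not generate the normal space. The proof uses meromorphic discs attached to the conormal bundle, a variational inequality for the cotangent lift of the map, and a reflection principle across totally real manifolds.
\end{abstract}

\maketitle

\section{Introduction}

Boundary regularity theorems connect holomorphic maps of domains with the differential geometry of their boundaries. The basic one is due to C.~Fefferman \cite{Fe}, and the survey \cite{PSS} describes much of the theory which grew out of it. Its local form says that a CR homeomorphism between smooth strictly pseudoconvex hypersurfaces is a smooth diffeomorphism (S.~Pinchuk and S.~Khasanov \cite{PK}; see also \cite{PT}). Here and below, a \emph{CR homeomorphism} is a homeomorphism $f$ such that both $f$ and $f^{-1}$ are CR in the sense of distributions.

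Submanifolds of higher codimension occur as edges of piecewise smooth domains and as Shilov boundaries of Siegel domains. For them the corresponding statement was known only under additional hypotheses. A CR diffeomorphism of class $\CC^1$ between smooth minimal Levi nondegenerate manifolds is smooth (A.~Tumanov \cite{Tu94}, B.~Lamel \cite{La}), so the difficulty is to obtain the first derivative. F.~Forstneri\v c \cite{Fo} treated homeomorphisms of strictly pseudoconvex manifolds which satisfy a further geometric condition, called over-extendability. A.~Tumanov \cite{Tu01} removed this condition, assuming that $f$ and $f^{-1}$ are H\"older continuous and that both manifolds are strictly pseudoconvex with generating Levi forms. To our knowledge this has remained the best general result, and the question whether continuity alone suffices has remained open. We answer it affirmatively.

\begin{theorem}\label{main}
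Let $M$ and $M'$ be smooth generic submanifolds of $\C^N$ and let $f:M\to M'$ be a CR homeomorphism. Suppose that $M$ is minimal and strictly pseudoconvex at $p$, and that $M'$ is minimal at $p'=f(p)$. Then $f$ is a smooth diffeomorphism near $p$ if and only if $M'$ is Levi nondegenerate at $p'$.
\end{theorem}

The definitions are recalled in Section~2. The symmetric form of the result is the exact counterpart of the theorem for hypersurfaces.

\begin{theorem}\label{classical}
Every CR homeomorphism between smooth minimal strictly pseudoconvex generic submanifolds of $\C^N$ is a smooth diffeomorphism. If the manifolds are real analytic, it extends biholomorphically to a neighborhood of every point.
\end{theorem}

Besides removing the H\"older hypothesis of \cite{Tu01}, these theorems replace the generating condition by minimality. In CR dimension $m$ and codimension $d>m^2$ the Levi form is never generating. Our theorems apply, for example, to the cubic $\{\re w_1=|z|^2,\ \re w_2=|z|^2\re z\}\subset\C^3$, and more generally to every minimal generic submanifold of a strictly pseudoconvex hypersurface, of finite type or not.

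Neither hypothesis in Theorem~\ref{classical} can be omitted. The manifold $S^3\times\R$ is strictly pseudoconvex and admits the CR homeomorphism $(x,t)\mapsto(x,t^{1/3})$. The manifold $S^3\times\C$ is minimal and admits $(x,w)\mapsto(x,w+h(x))$ for any continuous CR function $h$ on $S^3$. On the other hand, if the Levi form is indefinite in every conormal direction, then all CR functions extend holomorphically \cite{BP}. We do not treat the remaining case, where it is semidefinite in some conormal direction and definite in none.

Our guiding idea is the one used by B.~Coupet, H.~Gaussier and A.~Sukhov \cite{CGS} to prove Fefferman's theorem for almost complex structures. They lift the map to the cotangent bundle, in which the conormal bundle is totally real. They show that the lift respects the conormal bundles in a weak sense, and then apply a reflection principle along a family of attached discs. This scheme has its origins in \cite{We,NWY,Le,PK,Tu94}. In \cite{CGS} the weak boundary condition comes from the Hopf lemma, the Kobayashi metric and scaling. These tools use the fact that the map sends one side of $M$ onto one side of $M'$. In higher codimension $f$ extends only to a wedge, whose image may a priori approach $M'$ in an uncontrolled way.

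We obtain the boundary condition from a variational inequality instead. Stationary discs were introduced by L.~Lempert \cite{Le}, and their extremal property in higher codimension is the main tool of \cite{Tu01}. The image of such a disc under $f$ is only continuous, and Bishop's equation cannot be used to deform it along $M'$. The first new ingredient is to push this image \emph{off} $M'$, into the wedge where $f^{-1}$ extends. This needs no regularity, and it gives an inequality in the spirit of E.~Poletsky's Euler--Lagrange conditions \cite{Po}. The second is a construction, on any minimal strictly pseudoconvex manifold, of discs whose conormal lifts have a pole of high order and fill a wedge in the cotangent bundle. Lifts with higher order poles were used for jet determination by F.~Bertrand and G.~Della Sala \cite{BDS}. For recent work on stationary discs in higher codimension see \cite{BM}.

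We now describe the contents.

Section~2 recalls two totally real lifts of a generic manifold, and the theorems of Baouendi--Treves and Tumanov.

Section~3 gives the reflection principle in the form we need, for curves whose negative Fourier coefficients decay rapidly.

In Section~4 we extend $f$ and $f^{-1}$ to local polynomial hulls and prove the variational inequality. In Section~5 we construct the discs. One technical lemma is proved in the Appendix.

Section~6 is the main step. We show that the cotangent lift of $f$ has polynomial growth and that its boundary values along the discs are conormal to $M'$.

In Section~7 we pass to the $d$-th exterior power of the lift, apply the reflection principle and prove the theorems.

\section{Preliminaries}

Smooth means $\CC^\infty$. We write $\Delta$ for the unit disc and $\B(z,r)$ for Euclidean balls. Vectors are columns and covectors are rows. A \emph{disc attached to} a set $K\subset\C^N$ is a continuous map $\varphi:\bar\Delta\to\C^N$, holomorphic on $\Delta$, with $\varphi(\partial\Delta)\subset K$. Such a disc lies in the polynomial hull $\widehat K$ when $K$ is compact.

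\subsection{Generic submanifolds}
Let $M\subset\C^N$ be given locally by $\rho=(\rho_1,\dots,\rho_d)=0$, with $d\ge1$. Let $\partial\rho$ be the $d\times N$ matrix $(\partial\rho_j/\partial z_l)$. The manifold is \emph{generic} if this matrix has rank $d$. Then
$$
T_xM=\{X:\re\partial\rho(x)X=0\},\qquad H_xM=\ker\partial\rho(x),
$$
and $T_xM+iT_xM=\C^N$. We put $m=N-d$. For a row $c\in\R^d$, the \emph{Levi form} $L_{x,c}$ is the restriction to $H_xM$ of the complex Hessian of $c\rho=\sum c_j\rho_j$ at $x$.

\begin{definition}
The manifold $M$ is

$(i)$ \emph{strictly pseudoconvex} at $x$ if $L_{x,c}$ is positive definite for some $c$;

$(ii)$ \emph{Levi nondegenerate} at $x$ if the forms $L_{x,c}$, $c\in\R^d$, have trivial common kernel;

$(iii)$ \emph{minimal} at $x$ if no submanifold $S\subset M$ of smaller dimension passes through $x$ and satisfies $H_yM\subset T_yS$ for all $y\in S$.
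\end{definition}

The Levi form is called \emph{generating} if $L_{x,c}\ne0$ for all $c\neq0$. This implies minimality.

\subsection{Two totally real lifts}
The \emph{conormal bundle} of $M$ is
$$
\Sigma(M)=\{(x,c\,\partial\rho(x)):x\in M,\ c\in\R^d\}\subset\C^{2N}.
$$
It has real dimension $2N$.

For a $d\times N$ matrix $B$ and a set $J$ of $d$ indices, let $B_J$ be the square matrix formed by the corresponding columns. Let $J_0$ consist of the last $d$ indices. Where $(\partial\rho)_{J_0}$ is invertible, put
$$
P_J=\frac{\det(\partial\rho)_J}{\det(\partial\rho)_{J_0}},\qquad P=(P_J)_J,\qquad \cG(M)=\{(x,P(x)):x\in M\}.
$$
Thus $\cG(M)$ is the graph of $x\mapsto H_xM$ in Pl\"ucker coordinates. A submanifold is \emph{totally real} if its tangent spaces contain no complex line. The next lemma is classical \cite{We,Tu94,Tu01}.

\begin{lemma}\label{totreal}
$(i)$ If $L_{x,c}$ is nondegenerate, then $\Sigma(M)$ is totally real near $(x,c\,\partial\rho(x))$.

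$(ii)$ If $M$ is Levi nondegenerate at $x$, then $\cG(M)$ is totally real near $(x,P(x))$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{totreal}]
In both cases a complex tangent vector projects to some $X\in H_xM$. Write $\bar X=\sum\bar X_l\,\partial/\partial\bar z_l$.

$(i)$ Let $c_1$ and $c_2$ be the variations of $c$ along the vector and along its multiple by $i$. Comparing the fiber components gives $(ic_1-c_2)\partial\rho+2ic\,\bar X\partial\rho=0$. Restriction to $H_xM$ gives $X=0$, and then $c_1=c_2=0$.

$(ii)$ Here $\bar XP=0$. Up to sign, the nonconstant entries of $(\partial\rho)_{J_0}^{-1}\partial\rho$ are among the $P_J$. Hence $\bar X\partial\rho$ vanishes on $H_xM$, and $X=0$.
\end{proof}

\subsection{Approximation and minimality}
We use the following two results. Both are also proved in the book \cite{BER}.

\begin{theorem}[Baouendi--Treves \cite{BT}]\label{approx}
A continuous CR function on a smooth generic manifold is a uniform limit of holomorphic polynomials on some neighborhood of any given point.
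\end{theorem}

\begin{theorem}[Tumanov \cite{Tu88}; see also \cite{BRT}]\label{tumanov}
Let $M$ be smooth, generic and minimal at $p$.

$(i)$ Let $0<\alpha<1$. There are discs $\varphi$ attached to $M$, with $\varphi(1)=p$ and $\|\varphi-p\|_{\CC^{1,\alpha}}$ arbitrarily small, which have defect zero. For such a disc, consider the maps $v\in\CC^{1,\alpha}(\bar\Delta,\C^N)$, holomorphic on $\Delta$, such that
$$
v(1)=0,\qquad \re\partial\rho(\varphi)v=0\ \text{ on }\partial\Delta .
$$
Then the vectors $iv'(1)\in T_pM$ project onto $T_pM/H_pM$.

$(ii)$ For every compact neighborhood $K$ of $p$ in $M$, there are a neighborhood $U$ of $p$ in $\C^N$ and a nonempty open convex cone $\Gamma\subset\R^d$ such that the wedge $\{z\in U:\rho(z)\in\Gamma\}$ is contained in $\widehat K$.
\end{theorem}

\section{Regularity of one-sided curves in a totally real manifold}

The results of this section are versions of the smooth reflection principle of \cite{Ch,PK}; compare \cite[Section~4]{CGS}. We include proofs because we need uniform bounds for families.

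We write $\lambda=s+it$ and $\Delta_r^+=\{|\lambda|<r,\ t>0\}$, with $r<1$. Intervals of length less than $2\pi$ are identified with arcs of $\partial\Delta$ by $s\mapsto e^{is}$.

\subsection{One-sided distributions}

\begin{definition}
A distribution $u$ on an open interval $I$ is \emph{one-sided} if, for every $\chi\in\CC_0^\infty(I)$ and every $j$, the Fourier coefficients of $\chi u$ satisfy $\widehat{\chi u}(n)=O(|n|^{-j})$ as $n\to-\infty$. A family is \emph{uniformly one-sided} if it is bounded in $\mathcal D'(I)$ and these estimates are uniform.
\end{definition}

These properties are local. They are preserved by differentiation, and by multiplication by functions from a bounded subset of $\CC^\infty(I)$.

Let $\cA$ be the space of smooth functions $u$ on $\Delta_r^+$ with two properties: on every smaller half-disc $|u|\le Ct^{-\nu}$ for some $C$ and $\nu$; and $\bar\partial u$, extended by zero, is smooth on $\{|\lambda|<r\}$. A family is \emph{bounded in} $\cA$ if $C$ and $\nu$ are uniform and the functions $\bar\partial u$ are bounded in $\CC^\infty$.

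By the Cauchy transform, on every smaller half-disc $u\in\cA$ is the sum of a holomorphic function of polynomial growth and a function smooth on $\C$. Hence $\cA$ is an algebra, and the classical facts about boundary values of holomorphic functions apply to it. Namely, $u$ has a distributional boundary value $u^\flat$ on $(-r,r)$. If $u^\flat\in L^\ell_{loc}$, $1\le\ell<\infty$, then $u(\cdot+it)\to u^\flat$ in $L^\ell_{loc}$. If $u^\flat$ is bounded, or smooth, near a point, then so is $u$ up to the boundary near that point.

Let $\tilde\chi$ be a compactly supported extension of a test function $\chi$ such that $\bar\partial\tilde\chi$ vanishes to infinite order on $\R$. Stokes' formula gives
$$
\langle u^\flat,\chi e^{-ins}\rangle=2i\iint_{\Delta_r^+}\frac{\partial(\tilde\chi u)}{\partial\bar\lambda}\,e^{-in\lambda}\,ds\,dt .
$$
For $n\le0$ the integrand is $O(t^je^{-|n|t})$ for every $j$. So the boundary values of a bounded family in $\cA$ are uniformly one-sided. The same formula shows that if a bounded sequence in $\cA$ converges pointwise, then its boundary values converge in $\mathcal D'$ to the boundary value of the limit.

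\begin{lemma}\label{onesided}
$(i)$ A uniformly one-sided family whose real parts are bounded in $\CC^\infty(I)$ is bounded in $\CC^\infty(I)$. In particular, a real one-sided distribution is smooth.

$(ii)$ If $0\in I$, $w\in L^1_{loc}(I)$ and $s^kw$ is one-sided, then $w$ is one-sided.

$(iii)$ If $u\in\cA$ and $u^\flat=s^kw$ with $w$ locally bounded, then $u(\lambda)=O(|\lambda|^k)$ as $\lambda\to0$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{onesided}]
$(i)$ For real $\chi$ we have $\widehat{\chi u}(n)=2\,\widehat{\chi\re u}(n)-\overline{\widehat{\chi u}(-n)}$. For real $u$, apply this to $iu$.

$(ii)$ By induction we may take $k=1$. The function $(1-e^{is})w$ is one-sided, so $\widehat{\chi w}(n)-\widehat{\chi w}(n-1)$ decays rapidly as $n\to-\infty$. Since $\widehat{\chi w}(n)\to0$, summation gives the claim.

$(iii)$ The function $u/\lambda^k$ belongs to $\cA$. By $(ii)$, $(u/\lambda^k)^\flat-w$ is a one-sided distribution supported at $0$. Its Fourier coefficients are a polynomial in $n$, so it vanishes. Hence $u/\lambda^k$ is bounded near $0$.
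\end{proof}

\subsection{The reflection principle}

\begin{proposition}\label{reflection}
Let $\cG$ be a smooth totally real submanifold of $\C^n$, of any dimension. An equicontinuous, uniformly one-sided family of curves $u:I\to\cG$, with values in a compact subset of $\cG$, is bounded in $\CC^\infty(I)$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{reflection}]
By the theorem of M.~Riesz there is a constant $C_0$ such that
\begin{equation}\label{riesz}
\|\re w\|_{L^\ell}\le C_0\|\im w\|_{L^\ell}+C_0\sum_{j\le0}|\hat w(j)|
\end{equation}
for $\ell=2,4$ and all $w\in L^\ell(\partial\Delta,\C^n)$.

By compactness and equicontinuity we may work on a short interval. After a complex affine change of coordinates we then have $u=x+iy$ and $y=h(x)$, where $h$ is smooth on a ball of $\R^n$ and $\|dh\|\le1/(2C_0)$.

Let $D$ denote a difference quotient with small step, and let $\chi$ be a real test function. The distribution $Du^{(k)}$ is an average of translates of $u^{(k+1)}$. So for $w=\chi Du^{(k)}$ the sum in \eqref{riesz} is bounded independently of $u$ and of the step.

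For $k=0$ we have $|Dy|\le|Dx|/(2C_0)$. Then \eqref{riesz} with $\ell=4$ bounds $u'$ in $L^4_{loc}$. For $k\ge1$,
$$
|Dy^{(k)}|\le|Dx^{(k)}|/(2C_0)+e_k,
$$
where $e_1\le C|Dx|\,|x'|$ is bounded in $L^2_{loc}$. For $k\ge2$ the chain rule bounds $e_k$ in $L^2_{loc}$ as soon as $u$ is bounded in $W^{k,2}_{loc}$, because the derivatives of order less than $k$ are then locally bounded. By \eqref{riesz} with $\ell=2$ and induction, $u$ is bounded in $W^{k+1,2}_{loc}$ for every $k$.
\end{proof}

\section{Localization and variations of continuous discs}

From now on $M$, $M'$, $f$, $p$ and $p'$ are as in Theorem~\ref{main}, and $g=f^{-1}$. The two manifolds have the same codimension $d$, since they are homeomorphic. We assume $d\ge1$, the case $d=0$ being trivial. No condition on the Levi form of $M'$ is used before Section~7.

\subsection{Extension to the hulls}
Choose defining functions and linear coordinates so that $\partial\rho(p)=\partial\rho'(p')=(0,I_d)$ and the Levi form of $\rho_1$ at $p$ is positive definite. Adding a large multiple of $|\rho|^2$ to $\rho_1$ makes its complex Hessian positive definite. A quadratic holomorphic change of the coordinate $z_{m+1}$ then removes its pluriharmonic terms of order two.

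Consequently there are a ball $U$ centered at $p$ and an open ball $\mathfrak C\subset\R^d$ centered at $(1,0,\dots,0)$ such that $c\rho$ has positive definite real Hessian on $U$ for all $c\in\mathfrak C$. By convexity,
\begin{equation}\label{convex}
\re c\,\partial\rho(x)(z-x)\le0\qquad(c\in\mathfrak C,\ x\in M\cap U)
\end{equation}
for all $z\in M\cap U$, and hence for all $z$ in the convex hull of $M\cap U$.

Choose a compact neighborhood $K'$ of $p'$ in $M'$ such that $g(K')\subset U$ and $g$ is a uniform limit of polynomials on $K'$. By Theorem~\ref{tumanov}$(ii)$, $\widehat{K'}$ contains a wedge $\{w\in U':\rho'(w)\in\Gamma\}$, with $U'$ open. For $y\in M'\cap U'$ put
$$
\cV(y)=\{V\in\C^N:\re\partial\rho'(y)V\in\Gamma\},\qquad Q(y)=\partial\rho'(y)_{J_0}.
$$
The open convex cone $\cV(y)$ is invariant under translation by $T_yM'$.

Fix a basis $\gamma_1,\dots,\gamma_d$ of $\R^d$ contained in $\Gamma$. Fix a compact set $\cV_0\subset\cV(p')$ with nonempty interior which contains the vectors
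\begin{equation}\label{rotated}
e^{i\theta}(0,\gamma_j),\qquad 1\le j\le d,\quad |\theta|\le\frac\pi2-\frac1{4d}.
\end{equation}
Finally, choose a compact neighborhood $K\subset M\cap U$ of $p$ on which $f$ is a uniform limit of polynomials. We take it so small that $f(K)\subset K'\cap U'$ and
\begin{equation}\label{small}
\cV_0\subset\cV(y),\qquad \det Q(y)\ne0,\qquad|\arg\det Q(y)|\le\tfrac14\qquad(y\in f(K)).
\end{equation}

The approximating polynomials converge uniformly on $\widehat K$ and on $\widehat{K'}$. Their limits $F$ and $G$ are continuous extensions of $f$ and $g$, holomorphic in the interior. Let $\Omega$ be the interior of $\widehat K$.

\begin{lemma}\label{hull}
We have $F(\widehat K)\subset\widehat{K'}$ and $G\circ F=\mathrm{id}$ on $\widehat K$. The set $G(\widehat{K'})$ lies in the convex hull of $M\cap U$. In particular $F$ maps $\Omega$ biholomorphically onto an open set, with inverse $G$.
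\end{lemma}

\begin{proof}[Proof of Lemma~\ref{hull}]
A uniform limit of polynomials on $\widehat K$ attains its maximum modulus on $K$, and likewise for $K'$. Apply this to $h\circ F$ for polynomials $h$, then to the components of $G\circ F-\mathrm{id}$, and then to $e^{l\circ G}$ for linear forms $l$. The last assertion holds because an injective equidimensional holomorphic map is biholomorphic onto its image.
\end{proof}

We put $Y=(dF)^{-1}$ on $\Omega$. The \emph{cotangent lift} of $F$ is the holomorphic map $(z,\xi)\mapsto(F(z),\xi Y(z))$.

\subsection{A variational inequality}
Let $\varphi$ be a disc attached to $K$. Then $\psi=F\circ\varphi$ is a disc attached to $f(K)$. We call a polynomial map $V:\C\to\C^N$ \emph{admissible} if $V(\zeta)\in\cV(\psi(\zeta))$ for all $\zeta\in\partial\Delta$. By \eqref{small}, the constants in $\cV_0$ are admissible for every $\varphi$.

\begin{lemma}\label{variation}
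Let $V$ be admissible. For small $\tau>0$ the map
$$
v_\tau=\tau^{-1}\bigl(G(\psi+\tau V)-\varphi\bigr)
$$
is continuous on $\bar\Delta$, holomorphic on $\Delta$, and satisfies
\begin{equation}\label{varineq}
\re c\,\partial\rho(\varphi)\,v_\tau\le0\quad\text{on }\partial\Delta,\qquad c\in\mathfrak C.
\end{equation}
As $\tau\to0$ it converges to $Y(\varphi)V$, locally uniformly on $\Delta\cap\varphi^{-1}(\Omega)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{variation}]
On $\partial\Delta$ we have
$$
\rho'(\psi+\tau V)=2\tau\re\partial\rho'(\psi)V+O(\tau^2)\in\Gamma .
$$
So the disc $\psi+\tau V$ is attached to $\widehat{K'}$, and therefore lies in $\widehat{K'}$. Hence $G(\psi+\tau V)$ is a disc, with values in the convex hull of $M\cap U$. Now \eqref{varineq} follows from \eqref{convex}, and the convergence follows from Lemma~\ref{hull}.
\end{proof}

\begin{lemma}\label{enough}
Let $\zeta_1\in\partial\Delta$. The values at $\zeta_1$ of the admissible polynomials with coefficients in $\mathbb Q+i\mathbb Q$ are dense in $\cV(\psi(\zeta_1))$.
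\end{lemma}

\begin{proof}[Proof of Lemma~\ref{enough}]
Let $V_0\in\cV_0$ and $V_1\in\cV(\psi(\zeta_1))$. By convexity and continuity, there are $\varepsilon>0$ and an open arc $\omega\ni\zeta_1$ such that $V_0+h(V_1-V_0)\in\cV(\psi(\zeta))$ in each of two cases: when $\zeta\in\omega$ and $\operatorname{dist}(h,[0,1])\le\varepsilon$, and when $\zeta\in\partial\Delta$ and $|h|\le\varepsilon$.

Let $\varpi$ be a conformal map of $\Delta$ onto a thin ellipse contained in the $\varepsilon$-neighborhood of $[0,1]$, with $\varpi(0)=0$ and $\varpi(1)=1$. Put $h(\zeta)=\varpi\bigl(2^{-n}(1+\bar\zeta_1\zeta)^n\bigr)$, with $n$ so large that $|h|\le\varepsilon$ on $\partial\Delta\setminus\omega$. The map $V_0+h(V_1-V_0)$ satisfies the admissibility condition and equals $V_1$ at $\zeta_1$. This condition is open in the uniform norm, so it remains to approximate by polynomials.
\end{proof}

\section{Meromorphic discs attached to the conormal bundle}

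Let $E$ be a small open neighborhood of $(p,\partial\rho_1(p))$ in $\Sigma(M)$, consisting of points $(x,c\,\partial\rho(x))$ with $x\in K$ and $c\in\mathfrak C$. It is totally real by Lemma~\ref{totreal}. Choose real coordinates $(\pi,q)\in\R^{2N}\times\R^{2N}$ on a neighborhood of $E$ in which $E=\{q=0\}$. The $2N\times2N$ matrix $\partial q$ is invertible along $E$.

For a function $u$ on the closed disc we write $u[\lambda]=u(e^{i\lambda})$. Thus $u[0]=u(1)$ and $u[it]=u(e^{-t})$.

\begin{proposition}\label{discs}
There are an integer $k\geq0$, a neighborhood $\cO$ of a point $a_0\in\R^{4N}$, and a smooth map
$$
\cO\times(\bar\Delta\setminus\{0\})\ni(a,\zeta)\longmapsto\Phi_a(\zeta)=(\varphi_a(\zeta),\varphi_a^*(\zeta))\in\C^{2N}
$$
with the following properties.

$(i)$ The maps $\varphi_a$ and $\zeta^k\varphi^*_a$ extend holomorphically to $\Delta$, and $\Phi_a(\partial\Delta)\subset E$.

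$(ii)$ $\varphi_{a_0}(1)=p$ and $\varphi_{a_0}(0)\in\Omega$.

$(iii)$ The map $a\mapsto(\Phi_a[0],\partial_s\Phi_a[0])$ is a diffeomorphism of $\cO$ onto an open subset of the tangent bundle $TE$.
\end{proposition}

\subsection{Construction of the discs}
As in \cite{Gl} and \cite[Section~5]{CGS}, we solve a Riemann--Hilbert problem by the implicit function theorem. We do not compute partial indices, since raising the order of the pole removes the cokernel.

Fix $0<\alpha'<\alpha<1$. Let $\cB$ be the closure of the trigonometric polynomials in $\CC^{1,\alpha'}(\partial\Delta)$. This is a Banach algebra which contains $\CC^{1,\alpha}$, and composition with smooth functions acts smoothly on it. Let $\cB_\R$ consist of its real elements, and $\cB_+$ of those which extend holomorphically to $\Delta$. The Szeg\H o projection $\Pi:\cB\to\cB_+$ is bounded.

The next lemma is derived from Theorem~\ref{tumanov}$(i)$ in the Appendix.

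\begin{lemma}\label{jets}
Every neighborhood of $p$ in $M$ carries an attached disc $\varphi\in\cB_+^N$ with $\varphi(1)=p$ and the following properties.

$(i)$ The operator $v\mapsto\re\partial\rho(\varphi)v$ from $\cB_+^N$ to $\cB_\R^d$ has a bounded right inverse. Denote its kernel by $\cT$.

$(ii)$ The map $v\mapsto v(1)$ sends $\cT$ onto $T_pM$. The map $v\mapsto\partial_sv[0]$ sends $\{v\in\cT:v(1)=0\}$ onto $T_pM$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{discs}]
Take $\varphi$ as in Lemma~\ref{jets}, so small that the closed curve $\Phi^0=(\varphi,\partial\rho_1(\varphi))|_{\partial\Delta}$ lies in $E$.

\emph{Step 1: position of the pole.} By Lemma~\ref{jets}$(i)$, the attached discs near $\varphi$ form a Banach manifold with tangent space $\cT$ at $\varphi$. For $v\in\cT$ we have $v[it]\to v(1)$ as $t\to0$. If $v(1)=0$, then $t^{-1}v[it]\to i\partial_sv[0]$. By Lemma~\ref{jets}$(ii)$ these limits span $T_pM+iT_pM=\C^N$ over $\R$. So for small $t>0$, evaluation at $e^{-t}$ is a submersion at $\varphi$.

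All these discs lie in $\widehat K$, hence $\varphi(e^{-t})\in\Omega$. Composing $\varphi$ with an automorphism of $\Delta$ which fixes $1$, we may assume that $\varphi(0)\in\Omega$. This preserves the conclusions of Lemma~\ref{jets}.

\emph{Step 2: lifts without a holomorphy condition.} Let $\cX=\cB_+^N\times\cB^N$. For $\Phi\in\cX$ near $\Phi^0$ put
$$
\Psi(\Phi)=\bigl(q\circ\Phi,\ (\pi\circ\Phi)[0],\ \partial_s(\pi\circ\Phi)[0]\bigr)\in\cB_\R^{2N}\times\R^{4N}.
$$
Write $\Psi(\Phi^0)=(0,a_0)$ and $\cL=d\Psi(\Phi^0)$. We claim that $\cL$ is onto.

The sections of $TE$ along $\Phi^0$ are the pairs
\begin{equation}\label{tangentE}
\bigl(v,\ d(\partial\rho_1)_\varphi v+c\,\partial\rho(\varphi)\bigr),\qquad \re\partial\rho(\varphi)v=0,\quad c\in\cB_\R^d.
\end{equation}
Every element of $\cB_\R^{2N}$ equals $dq(v_0,\eta_0)$ for some $(v_0,\eta_0)\in\cB^{2N}$. By Lemma~\ref{jets}$(i)$ there is $v_1\in\cB_+^N$ with $\re\partial\rho(\varphi)(v_1-v_0)=0$. Add to $(v_0,\eta_0)$ a section \eqref{tangentE} with $v=v_1-v_0$. The result lies in $\cX$ and has the same image under $dq$. So the first component of $\cL$ is onto.

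Its kernel consists of the sections \eqref{tangentE} with $v\in\cT$ and $c$ arbitrary. By Lemma~\ref{jets}$(ii)$, they realize every $1$-jet at $\zeta=1$ of a section of $TE$. This proves the claim.

\emph{Step 3: meromorphic lifts.} Let $\cX_k=\cB_+^N\times\zeta^{-k}\cB_+^N$. These spaces increase with $k$, and their union is dense in $\cX$.

The first component of $\cL$ is $W\mapsto2\re(DW)$, where the matrix $D=\partial q(\Phi^0)$ is invertible. The commutator $[\Pi,D^{-1}]$ is compact, because the entries of $D^{-1}$ are limits in $\cB$ of trigonometric polynomials, whose commutators with $\Pi$ have finite rank. Given $y\in\cB^{2N}_\R$, let $y_+\in\cB_+^{2N}$ satisfy $2\re y_+=y$ and $\im y_+(0)=0$. Then $W=\Pi(D^{-1}y_+)$ belongs to $\cX_0$, and
$$
2\re(DW)=y+2\re\bigl(D[\Pi,D^{-1}]y_+\bigr).
$$
So $\cL|_{\cX_0}$ has a right inverse modulo compact operators.

It follows that the spaces $\cL(\cX_k)$ are closed and of finite codimension. They increase, and their union is dense by Step~2. Hence $\cL|_{\cX_{k_0}}$ is onto for some $k_0$. Being onto and right invertible modulo compact operators, it has a bounded right inverse $S$.

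By the implicit function theorem, the equation $\Psi(\Phi^1+Sy)=(0,a)$ has a small solution $y=y(\Phi^1,a)$, which depends smoothly on $(\Phi^1,a)$ near $(\Phi^0,a_0)$ in $\cX\times\R^{4N}$. Choose $k\ge k_0$ and $\Phi^1\in\cX_k$ close to $\Phi^0$. Put $\Phi_a=\Phi^1+Sy(\Phi^1,a)\in\cX_k$. Properties $(i)$--$(iii)$ hold, and $a\mapsto\Phi_a$ is smooth with values in $\cX_k$.

\emph{Step 4: smoothness.} The curves $\Phi_a|_{\partial\Delta}$ have no Fourier coefficients of index less than $-k$. By Proposition~\ref{reflection} they are bounded in $\CC^\infty$, locally uniformly in $a$.

Let $W$ be a derivative of $\Phi_a$ of some order with respect to $a$. Differentiating $q\circ\Phi_a=0$ expresses $\re(\partial q(\Phi_a)W)$ in terms of derivatives of lower order. By induction on the order and Lemma~\ref{onesided}$(i)$, the function $\partial q(\Phi_a)W$ is bounded in $\CC^\infty(\partial\Delta)$, locally uniformly in $a$. Hence so is $W$. Therefore $\zeta^k\Phi_a(\zeta)$ is smooth on $\cO\times\bar\Delta$.
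\end{proof}

\subsection{Filling a wedge in the cotangent bundle}

\begin{lemma}\label{filling}
For every neighborhood $\cO_1\subset\cO$ of $a_0$ there are a neighborhood $\cO_2\subset\cO_1$ of $a_0$ and numbers $r,\varepsilon>0$ such that
$$
\B(\Phi_a[\lambda],\varepsilon t)\subset\{\Phi_{b}[it]:b\in\cO_1\}
$$
for all $a\in\cO_2$ and $\lambda=s+it\in\Delta_r^+$. In particular $\B(\varphi_a[\lambda],\varepsilon t)\subset\Omega$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{filling}]
The map $\Theta(b,t)=\bigl(\pi(\Phi_b[it]),\,t^{-1}q(\Phi_b[it])\bigr)$ is smooth up to $t=0$, and
$$
\Theta(b,0)=\bigl(\pi(\Phi_b[0]),\,dq(i\partial_s\Phi_b[0])\bigr).
$$
Since $E$ is totally real of maximal dimension, $dq$ maps $iT_eE$ isomorphically onto $\R^{2N}$ for every $e\in E$. By Proposition~\ref{discs}$(iii)$, $\Theta(\cdot,0)$ is therefore a local diffeomorphism. So for all small $t$ the set $\Theta(\cO_1,t)$ contains a fixed neighborhood of $\Theta(a_0,0)$.

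If $Z\in\B(\Phi_a[\lambda],\varepsilon t)$, then
$$
(\pi(Z),t^{-1}q(Z))=\Theta(a_0,0)+O(|a-a_0|+|\lambda|+\varepsilon).
$$
For small $\cO_2$, $r$ and $\varepsilon$, this point equals $\Theta(b,t)$ for some $b\in\cO_1$. That means $Z=\Phi_b[it]$. The last assertion follows by projection, since the discs $\varphi_b$ lie in $\widehat K$.
\end{proof}

\section{Boundary behavior of the cotangent lift}

Fix a neighborhood $\cO_1\Subset\cO$ of $a_0$ and $r_1>0$ such that the points $\varphi_a(\zeta)$, for $a\in\cO_1$ and $|\zeta|\le r_1$, stay in a compact subset of $\Omega$. Let $\cO_2$, $r$ and $\varepsilon$ be given by Lemma~\ref{filling}. Put $I=(-r,r)$ and $\psi_a=F\circ\varphi_a$.

Since $F$ is uniformly continuous on $\widehat K$, the Cauchy estimates on the balls of Lemma~\ref{filling} give
\begin{equation}\label{cauchy}
\|dF(\varphi_a[\lambda])\|=o(1/t)\qquad(t\to0).
\end{equation}
We need an estimate for the inverse matrix, and we need to identify its boundary values.

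\begin{proposition}\label{lift}
$(i)$ There is a constant $C$ such that $\|Y\|\le Ct^{-2}$ on $\B(\varphi_a[\lambda],\varepsilon t/2)$ for all $a\in\cO_2$ and $\lambda\in\Delta_r^+$.

$(ii)$ For $a\in\cO_2$, the $d\times N$ matrix of distributions $\beta_a=\partial\rho(\varphi_a)\,(Y\circ\varphi_a)^\flat$ on $I$ has the form
\begin{equation}\label{conormal}
\beta_a=A_a\,\partial\rho'(\psi_a),
\end{equation}
where $A_a$ is a real $d\times d$ matrix with entries in $L^{4d}_{loc}(I)$.
\end{proposition}

Formula \eqref{conormal} is the weak sense in which the cotangent lift maps $\Sigma(M)$ to $\Sigma(M')$. It replaces the statement on cluster sets in \cite[Section~8]{CGS}.

\subsection{Growth of the lift}

\begin{proof}[Proof of Proposition~\ref{lift}$(i)$]
Let $b\in\cO_1$ and $V\in\cV_0$, and let $v_\tau$ be the corresponding variation of $\varphi_b$. Consider the scalar function
$$
h=\varphi_b^*\,v_\tau=\sum_{n\ge-k}h_n\zeta^n .
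$$
On the circle $|\zeta|=r_1$ it is bounded uniformly in $b$, $V$ and small $\tau$. Hence so are the coefficients $h_n$ with $|n|\le k$.

On $\partial\Delta$ we have $\varphi_b^*=c(\zeta)\partial\rho(\varphi_b)$ with $c(\zeta)\in\mathfrak C$. So $\re h\le0$ there, by \eqref{varineq}. For $n>k$ this gives
$$
|h_n|=2\,|\widehat{\re h}(n)|\le2|\re h_0|.
$$
All the coefficients are thus uniformly bounded, and $|h[it]|\le C/t$ for $0<t<r$. Let $\tau\to0$. Since $\cV_0$ spans $\C^N$, we obtain
$$
|\varphi_b^*[it]\,Y(\varphi_b[it])|\le C/t\qquad\text{whenever }\varphi_b[it]\in\Omega .
$$

Now let $z\in\B(\varphi_a[\lambda],\varepsilon t/2)$. By Lemma~\ref{filling} and the last estimate, $|\xi Y(z)|\le C/t$ for every covector $\xi\in\B(\varphi_a^*[\lambda],\varepsilon t/2)$. Taking differences of such covectors gives $\|Y(z)\|\le Ct^{-2}$.
\end{proof}

\subsection{Boundary values of the lift}
We recall a classical fact. Let $h$ be holomorphic on $\Delta$, without zeros, with $|\arg h|\le1/\ell$. Then $\re h^\ell\ge|h|^\ell\cos1$. So $h$ belongs to the Hardy space $H^\ell$, and
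\begin{equation}\label{sector}
\|h\|_{H^\ell}^\ell\le|h(0)|^\ell/\cos1 .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{lift}$(ii)$]
We fix $a$ and omit it from the notation.

\emph{Step 1: passage to the limit.} Let $V$ be any admissible polynomial. By part $(i)$, segments issuing from $\psi[\lambda]$, of length less than $c_1t^3$, lift under $F$ to curves in $\B(\varphi[\lambda],\varepsilon t/2)$. Here $c_1>0$ is a constant. So $G$ is holomorphic on $\B(\psi[\lambda],c_1t^3)$, and $\|dG\|\le Ct^{-2}$ there.

If $\tau|V[\lambda]|<c_1t^3$, it follows that $|v_\tau[\lambda]|\le Ct^{-2}$. Otherwise $|v_\tau[\lambda]|\le C/\tau\le C't^{-3}$, because $G$ is bounded. The family $(v_\tau)$ is therefore bounded in $\cA$, and its boundary values converge to $(Y\circ\varphi)^\flat V$ in $\mathcal D'(I)$. From \eqref{varineq} we obtain
\begin{equation}\label{negative}
\re(c\,\beta V)\le0\ \text{ on }I\qquad(c\in\mathfrak C,\ V\text{ admissible}).
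\end{equation}

\emph{Step 2: the boundary values are conormal.} Both $\mathfrak C$ and $\cV_0$ have interior points. So \eqref{negative} shows that the entries of $\beta$ are complex Radon measures. Write $\beta=\beta^0\mu$, where $\mu$ is a positive measure and $\beta^0$ is a bounded Borel matrix function.

Apply \eqref{negative} to the countably many rational $c\in\mathfrak C$ and admissible $V$ with rational coefficients. By Lemma~\ref{enough}, for $\mu$-almost every $s$ and every $c\in\mathfrak C$, the real linear form $V\mapsto\re(c\,\beta^0(s)V)$ is nonpositive on $\cV(\psi[s])$. This cone is invariant under translation by $T_{\psi[s]}M'$, so the form vanishes on $T_{\psi[s]}M'$. Thus $c\,\beta^0(s)$ is a real combination of the rows of $\partial\rho'(\psi[s])$. Since $\mathfrak C$ spans $\R^d$, formula \eqref{conormal} holds with the real matrix of measures $A=\beta_{J_0}Q(\psi)^{-1}$.

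\emph{Step 3: integrability.} Apply \eqref{negative} to the vectors \eqref{rotated}. It shows that the measure $\nu=-c\,\beta_{J_0}\gamma_j$ takes its values in the convex sector $|\arg|\le1/(4d)$.

Let $\chi\ge0$ be a test function. Since $\nu$ is one-sided, $\chi\nu=\nu_++\nu_-$, where $\nu_-$ is smooth and $\nu_+$ has no negative Fourier coefficients. For a large constant $C>0$, the function $C-\nu_-$ takes its values in the interior of the sector. So does the Poisson integral of $\nu_++C=\chi\nu+(C-\nu_-)$, which is holomorphic. By \eqref{sector} it belongs to $H^{4d}$. Hence $\nu\in L^{4d}_{loc}$. Varying $c$ and $j$, we find that $\beta_{J_0}$, and therefore $A$, has entries in $L^{4d}_{loc}$.
\end{proof}

\section{Regularity along the discs and proof of the main results}

We now assume that $M'$ is Levi nondegenerate at $p'$. The rows of $\beta_a$ are not yet known to be bounded, or to lie in the totally real part of $\Sigma(M')$. We avoid both difficulties by taking their exterior product. Let $P'=(P'_J)$ be the map of Subsection~2.2 for $M'$.

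\begin{proposition}\label{along}
There are a neighborhood $\cO_3$ of $a_0$ and an interval $I_3\ni0$ such that the curves $s\mapsto\psi_a[s]$, $a\in\cO_3$, are bounded in $\CC^\infty(I_3)$.
\end{proposition}

\subsection{Reflection of the Pl\"ucker coordinates}
By Borel's lemma, choose a $d\times N$ matrix $R_a(\lambda)$, smooth in $(a,\lambda)$, such that $R_a(s)=\partial\rho(\varphi_a[s])$ and $\bar\partial R_a$ vanishes to infinite order on $\R$. Put
\begin{equation}\label{defB}
B_a(\lambda)=R_a(\lambda)\,Y(\varphi_a[\lambda]),\qquad\text{so that}\qquad B_a(\lambda)\,dF(\varphi_a[\lambda])=R_a(\lambda).
\end{equation}
By Proposition~\ref{lift}$(i)$, the entries of $B_a$, $a\in\cO_2$, are bounded in $\cA$. Moreover $B_a^\flat=\beta_a$.

Let $\kappa_a$ be the holomorphic function on $\Delta$ with $\re\kappa_a(0)=0$ whose imaginary part is the Poisson integral of $\arg\det Q(\psi_a)$. By \eqref{small} and \eqref{sector}, the functions $e^{\pm\kappa_a}$ are bounded in $H^4$. In particular they are uniformly $O(t^{-1/4})$. So the functions
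$$
u_{a,J}(\lambda)=e^{-\kappa_a[\lambda]}\det B_a(\lambda)_J
$$
are bounded in $\cA$. For fixed $\lambda$ they depend continuously on $a$.

\begin{lemma}\label{minors}
The distributions $\sigma_a=u_{a,J_0}^\flat$ are real functions. They are bounded in $\CC^\infty(I)$ and depend continuously on $a$ in that space. For every $J$,
\begin{equation}\label{plucker}
u_{a,J}^\flat=\sigma_a\,P'_J(\psi_a).
\end{equation}
The function $\sigma_{a_0}$ vanishes to order at most $d$ at $s=0$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{minors}]
The entries of $B_a$ attain their boundary values in $L^{4d}_{loc}$, and $e^{-\kappa_a}$ attains its own in $L^4$. By H\"older's inequality we may compute $u_{a,J}^\flat$ pointwise almost everywhere. Formula \eqref{conormal} then gives \eqref{plucker} and
\begin{equation}\label{sigma}
\sigma_a=e^{-\re\kappa_a}\,|\det Q(\psi_a)|\,\det A_a .
\end{equation}
So $\sigma_a$ is real. By Lemma~\ref{onesided}$(i)$ the family $(\sigma_a)$ is bounded in $\CC^\infty(I)$. It is continuous in $a$ with values in $\mathcal D'(I)$, hence also with values in $\CC^\infty(I)$.

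Suppose that $\sigma_{a_0}=O(s^{d+1})$. By \eqref{plucker} and Lemma~\ref{onesided}$(iii)$, every $d\times d$ minor of $B_{a_0}(it)$ is $O(t^{d+3/4})$. By \eqref{cauchy}, \eqref{defB} and the Cauchy--Binet formula, every $d\times d$ minor of $R_{a_0}(it)$ tends to zero. This is impossible, since $R_{a_0}(0)=\partial\rho(p)$ has rank $d$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{along}]
In Steps 1 and 2 we take $a=a_0$ and omit it from the notation.

\emph{Step 1: the central disc.} By Lemma~\ref{minors}, $\sigma=s^j\tilde\sigma$, where $\tilde\sigma$ is smooth and $\tilde\sigma(0)\ne0$. By \eqref{plucker}, $s^jP'(\psi)$ is one-sided near $0$. By Lemma~\ref{onesided}$(ii)$, so is $P'(\psi)$. Thus $(\psi,P'(\psi))$ is, near $s=0$, a continuous one-sided curve in $\cG(M')$. This manifold is totally real near $(p',P'(p'))$ by Lemma~\ref{totreal}. By Proposition~\ref{reflection}, $\psi[s]$ is smooth near $s=0$.

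\emph{Step 2: $\sigma(0)\neq0$.} Near $0$ the matrix $A=\beta_{J_0}Q(\psi)^{-1}$ is now both real and one-sided. So it is smooth. Hence $\beta$ is smooth near $0$, and $B$ is smooth up to the boundary there, with
\begin{equation}\label{Bzero}
B(0)=A(0)\,\partial\rho'(p').
\end{equation}
Suppose that $cA(0)=0$ for some $c\in\R^d$. Then $cB(it)=O(t)$. By \eqref{cauchy} and \eqref{defB}, $cR(it)\to0$, which forces $c=0$. So $A(0)$ is invertible. The function $\kappa[\lambda]$ is smooth up to the boundary near $0$, since $\im\kappa[s]$ is smooth there. Now \eqref{sigma} gives $\sigma(0)\ne0$.

\emph{Step 3: uniformity.} By Lemma~\ref{minors}, $|\sigma_a(s)|$ is bounded below for $(a,s)$ near $(a_0,0)$. Dividing \eqref{plucker} by $\sigma_a$ shows that the curves $(\psi_a,P'(\psi_a))$ are uniformly one-sided on a fixed interval around $0$. They are equicontinuous, because $f$ is uniformly continuous on $K$. On a smaller neighborhood of $(a_0,0)$ they stay in a compact subset of the totally real part of $\cG(M')$. Proposition~\ref{reflection} gives the result.
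\end{proof}

\subsection{Proof of the theorems}

\begin{proof}[Proof of Theorem~\ref{main}]
The condition is necessary, because a smooth CR diffeomorphism preserves Levi nondegeneracy. We prove that it is sufficient.

\emph{Step 1: $f$ is smooth near $p$.} Let $n=\dim M$. By Proposition~\ref{discs}$(iii)$, the map $a\mapsto(\varphi_a[0],\partial_s\varphi_a[0])$ is a submersion into $TM$. So we can choose $a_1,\dots,a_n$ in the interior of $\cO_3$ such that $\varphi_{a_j}[0]=p$ and the vectors $X_j=\partial_s\varphi_{a_j}[0]$ form a basis of $T_pM$.

Through each $a_j$ choose an $(n-1)$-dimensional submanifold of $\cO_3$ which $a\mapsto\varphi_a[0]$ embeds as a hypersurface of $M$ transverse to $X_j$. Then $(a,s)\mapsto\varphi_a[s]$ is a smooth chart of $M$ at $p$. Let $Z_j$ be the vector field $\partial/\partial s$ of this chart.

By Proposition~\ref{along}, all the distributions $Z_j^lf$ are locally bounded on a fixed neighborhood of $p$. The fields $Z_j$ form a frame near $p$, so the operators $\sum_jZ_j^{2l}$ are elliptic on a neighborhood independent of $l$. By elliptic regularity, $f$ is smooth there.

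\emph{Step 2: the limit of $dF$.} Since $f$ is CR, $df_p$ extends to a complex linear map $\Lambda$ of $\C^N$. Put $z_t=\varphi_{a_0}[it]$, and apply Lemma~\ref{filling} with $\cO_3$ in place of $\cO_1$. There is $\varepsilon_1>0$ such that, for small $t$, each $z\in\B(z_t,\varepsilon_1t)$ equals $\varphi_b[it]$ for some $b\in\cO_3$.

Put $x=\varphi_b[0]$ and $X=\partial_s\varphi_b[0]$. The bounded holomorphic maps $\psi_b$ are uniformly of class $\CC^2$ up to the boundary near $\zeta=1$, by Proposition~\ref{along}. Therefore
$$
z=x+itX+O(t^2),\qquad F(z)=f(x)+it\,df_x(X)+O(t^2).
$$
Since $|x-p|=O(t)$, we get $F(z)=p'+\Lambda(z-p)+O(t^2)$ on $\B(z_t,\varepsilon_1t)$. The Cauchy estimates give $dF(z_t)\to\Lambda$.

\emph{Step 3: $\Lambda$ is invertible.} Letting $t\to0$ in \eqref{defB} and using \eqref{Bzero}, we obtain
$$
A_{a_0}(0)\,\partial\rho'(p')\,\Lambda=\partial\rho(p).
$$
Hence $\ker\Lambda\subset H_pM$. Take $c\in\mathfrak C$ and put $c'=cA_{a_0}(0)$. Then $f$ pulls the conormal $c'\partial\rho'(p')$ back to $c\,\partial\rho(p)$. By the invariance of the Levi form under smooth CR maps,
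$$
L'_{p',c'}(\Lambda X,\Lambda X)=L_{p,c}(X,X)>0\qquad(0\ne X\in H_pM).
$$
So $\ker\Lambda=0$, and $f$ is a diffeomorphism near $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{classical}]
Strict pseudoconvexity implies Levi nondegeneracy, so the first assertion follows from Theorem~\ref{main}.

For the second we use the theorem of Baouendi, Jacobowitz and Treves \cite{BJT}. It states that a smooth CR diffeomorphism between real analytic generic manifolds extends holomorphically near a point if it extends holomorphically to a wedge there and the target is essentially finite. Levi nondegeneracy implies essential finiteness, and the wedge is provided by Theorems~\ref{approx} and~\ref{tumanov}. The differential of the extension is the invertible map $\Lambda$.
\end{proof}

\section{Appendix: first jets of infinitesimal deformations}

\begin{proof}[Proof of Lemma~\ref{jets}]
Let $\varphi$ be a small disc given by Theorem~\ref{tumanov}$(i)$. Split $v=(v_1,v_2)\in\C^m\times\C^d$, and split $\partial\rho(\varphi)=(D_1,D_2)$ accordingly. Then $D_1(1)=0$ and $D_2(1)=I_d$, and $D_2$ is close to $I_d$ in $\cB$. The operator
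$$
v_2\longmapsto\bigl(\re(D_2v_2),\ \im v_2(1)\bigr)
$$
is an isomorphism of $\cB_+^d$ onto $\cB_\R^d\times\R^d$. Indeed, it is a small perturbation of the operator with $D_2=I_d$. This proves $(i)$.

It also shows that an element of $\cT$ is determined by an arbitrary $v_1\in\cB_+^m$ and an arbitrary value of $\im v_2(1)$. So $v\mapsto v(1)$ maps $\cT$ onto $T_pM=\C^m\times i\R^d$. If $\im v_2(1)=0$, then $v_2(1)=0$ and
\begin{equation}\label{vtwo}
\|v_2\|_\cB\le C\|D_1v_1\|_\cB .
\end{equation}

Let $\mathcal R\subset T_pM$ be the space of vectors $\partial_sv[0]=iv'(1)$, where $v\in\cT$ and $v(1)=0$. By Theorem~\ref{tumanov}$(i)$ it projects onto $T_pM/H_pM$. It remains to show that it contains $H_pM=\C^m\times\{0\}$.

For $0<\delta<1$ put
$$
\vartheta_\delta(\zeta)=\frac{\delta(\zeta-1)}{1+\delta-\zeta}.
$$
Then $\vartheta_\delta(1)=0$ and $\vartheta_\delta'(1)=1$. On $\partial\Delta$ we have
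$$
|\vartheta_\delta|\le\delta,\qquad
|\vartheta_\delta'|\le\frac{C\delta^2}{(\delta+|1-\zeta|)^2},\qquad
|\vartheta_\delta''|\le\frac{C\delta^2}{(\delta+|1-\zeta|)^3}.
$$
Since $|D_1(\zeta)|\le C|1-\zeta|$, both $\vartheta_\delta$ and $D_1\vartheta_\delta'$ are $O(\delta)$ and have bounded Lipschitz constants. Their $\CC^{\alpha'}$ norms are therefore $O(\delta^{1-\alpha'})$. Consequently $\|D_1\vartheta_\delta\|_\cB\to0$ as $\delta\to0$.

Given $X\in\C^m$, take the element of $\cT$ with $v_1=-i\vartheta_\delta X$ and $\im v_2(1)=0$. It vanishes at $1$, and \eqref{vtwo} shows that $\partial_sv[0]\to(X,0)$. The finite dimensional space $\mathcal R$ is closed, so it contains $(X,0)$.
\end{proof}

\end{document}
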